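\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\curl}{\operatorname{curl}}

\title{Weak limits of unknots and the helicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arnold showed that helicity prevents a divergence-free field from relaxing to zero energy. Helicity can be cancelled by a perturbation which is arbitrarily small in $L^1$, but we show that the obstruction survives all such perturbations, and even weak limits. We bound the helicity of a knot or a field, averaged at any scale, by its length and its topological complexity, with no assumption on the geometry below that scale. It follows (1) that a weak limit of unknots with bounded length density has zero helicity, and that for flux tubes this is the only constraint, and (2) that in every level set of the helicity the fields which cannot be relaxed contain an $L^1$-open dense set, while no orbit of the volume-preserving diffeomorphisms is $L^1$-dense.
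\end{abstract}

\maketitle

\section{Introduction}

The helicity of a divergence-free field in $\R^3$ is the average linking number of its field lines \cite{Arnold}. It is conserved when the field is carried by a flow, and it bounds the energy from below, so a helical magnetic field cannot relax to zero. Arnold and Khesin asked for further bounds of this kind for fields of zero helicity \cite{AK}, \cite[Problem 34]{KMS}. The prospect of such applications to plasma physics is among the reasons for studying link-homotopy invariants given by Cohen, Komendarczyk, Koytcheff and Shonkwiler \cite{CKKS}. Three facts make the problem difficult.

First, the classical substitutes for helicity depend on special field lines. Freedman and He \cite{Freedman,FH} bound the energy of a field with knotted or linked invariant tubes, and higher linking integrals do so in terms of Milnor's invariants \cite{LS,Kom}. Such tubes can be destroyed by a perturbation of arbitrarily small energy.

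Second, invariants defined for all fields tend to reduce to the helicity. This happens to the asymptotic signature, concordance and finite type invariants of ergodic fields \cite{GG,Baader,BM}, and to every sufficiently regular invariant \cite{Kud,EPT}. There are exceptions, such as the trunkenness \cite{DR}, and Cardona, Chaidez and Torres de Lizaur \cite{CCT} have used dynamical invariants to obstruct the $C^1$-density of orbits in the level sets of the helicity. We know of no earlier energy bound which holds on a whole $L^2$-neighborhood of a field of zero helicity.

Finally, the helicity itself is fragile. It is continuous in $L^{3/2}$ but not in $L^p$ for $p<3/2$, because linking at tiny scales can cancel the linking at large scales at almost no cost in length. An unknot, too, can be as contorted as one likes below any given scale. One might therefore expect every field to be a weak limit of topologically trivial ones.

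In this paper we show that this is false: helicity present at one scale, or inside one ball, cannot be undone by helicity at much smaller scales or outside the ball. In particular, unknots whose length does not concentrate cannot converge to a helical field. This gives energy bounds for an open and dense set of fields of zero helicity, with no hypothesis on their dynamics. It also shows that the writhe of a thick unknot is almost linear in its length.

The proof plays two invariants from knot Floer homology against each other. The torsion order \cite{JMZ} is a maximum over connected summands, so the small pieces of a simple knot are again simple, however contorted they look. A combination of $\tau$ and $\Upsilon$ \cite{OS,OSS} is additive, vanishes on simple knots, and measures linking on large cables. The principle that an almost additive invariant which vanishes on small pieces ignores small scales comes from $C^0$ symplectic topology \cite{EPP,CHMSS}; Edtmair and Seyfaddini \cite{ES} used results from that subject to prove that the helicity of a field without zeros is a topological invariant. Estimating asymptotic invariants by cutting along saddles goes back to \cite{GG,Baader}.

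Section~\ref{sec:helicity} contains the definitions and the statement of the main theorem. In Section~\ref{sec:transition} we pass from fields to knots, and in Section~\ref{sec:invariants} we establish what we need about the two invariants. The main theorem is proved in Section~\ref{sec:proof}. Section~\ref{sec:applications} gives the applications and a converse for flux tubes.

\section{The helicity}\label{sec:helicity}

By a \emph{field} we mean a smooth, compactly supported, divergence-free vector field $B$ on $\R^3$. Its helicity is
\begin{equation}\label{eq:gauss}
H(B)=\int A\cdot B\,dx=\frac1{4\pi}\iint\frac{\det(B(x),B(y),x-y)}{|x-y|^3}\,dx\,dy,\qquad \curl A=B .
\end{equation}
This quadratic form is continuous on $L^{3/2}$, by the Hardy--Littlewood--Sobolev inequality, and it is additive over fields supported in disjoint balls. Here and below a \emph{ball} is the image of a closed round ball under a diffeomorphism of $\R^3$, unless a radius is mentioned.

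A diffeomorphism $\phi$ of $\R^3$ acts on fields by the rule which preserves fluxes,
\[
(\phi_*B)(\phi(x))=D\phi(x)B(x)/|\det D\phi(x)| .
\]
Define
\[
\E(B)=\inf_\phi\|\phi_*B\|_{L^{3/2}} .
\]
If $B$ is supported in a bounded open set $\Omega$ and $\phi$ preserves volume, H\"older's inequality bounds the energy of $\phi_*B$:
\[
\|\phi_*B\|_{L^2}^2\geq \operatorname{vol}(\Omega)^{-1/3}\,\E(B)^2 .
\]
Thus a field with $\E(B)>0$ cannot be relaxed. Arnold's inequality, in the form given in \cite{FH}, says that $|H(B)|\leq C\,\E(B)^2$. The following question is in the spirit of \cite[\S I.9 and Chapter III]{AK}.

\begin{prob}\label{q}
Is there an obstruction to relaxing fields of zero helicity which is stable under rough perturbations? Can an orbit of the volume-preserving diffeomorphisms be dense in a level set of $H$?
\end{prob}

We treat knots alongside fields. A \emph{knot} $K$ is an oriented, piecewise smooth, simple closed curve. We identify it with the vector measure $T\,ds$, where $T$ is the unit tangent, so that $|K|$ is the arclength measure. A \emph{saddle move} is an oriented band surgery, or what is called a reconnection in fluid dynamics. Let $\br(K)$ be the bridge number, $\cro(K)$ the crossing number, and $\rec(K)$ the least number of saddle moves which turn $K$ into the unknot. Put
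\[
\beta(K)=\min\bigl\{\br(K),\ \rec(K),\ \sqrt{\cro(K)}\bigr\}.
\]

Let $J_j$ be either a sequence of fields $B_j$ or a sequence of \emph{normalized knots} $K_j/N_j$, where $N_j>0$. We say that $J_j$ \emph{converges to} $(B,\rho)$ if $J_j\to B$ and $|J_j|\to\rho$ weakly, that is, in the bounded Lipschitz norm on finite measures. Then $|B|\leq\rho$, and the difference records the flux which cancels in the limit. The \emph{complexity} of the sequence is
\[
\omega=\liminf_j\E(B_j)\qquad\text{or}\qquad \omega=\liminf_j\beta(K_j)/N_j ,
\]
respectively. For instance, $\omega=0$ for any sequence of unknots.

Fix a smooth radial probability density $\eta$ supported in the unit ball, and let $\eta_\delta(x)=\delta^{-3}\eta(x/\delta)$. For a finite measure $\rho$ let $\|\rho\|$ be its mass, and let
\[
m_\delta(\rho)=\sup_x\ \delta^{-1}\rho\{y:|y-x|\leq\delta\}.
\]
Throughout, $C$ denotes a constant which depends at most on $\eta$ and may change from line to line.

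\begin{mthm}
Suppose that a sequence of fields or of normalized knots has complexity $\omega$ and converges to $(B,\rho)$, where $\rho$ is supported in a ball of radius $R$. Then for $0<\delta\leq R/2$,
\begin{equation}\label{eq:main}
|H(B*\eta_\delta)|\leq C\,\frac{\|\rho\|}{\delta}\,\bigl(\omega+m_\delta(\rho)\bigr)\log\frac R\delta .
\end{equation}
The same holds for the restrictions of $B$ and $\rho$ to any ball $V$ whose boundary misses the support of $\rho$.

In particular, if $\omega=0$ and $\rho\in L^p$ for some $p>3$, then $H(B)=0$, and $H(B|_V)=0$ for every such $V$.
\end{mthm}

Constant sequences are allowed, so \eqref{eq:main} is also an inequality for a single field or a single knot. No bound on curvature, thickness or energy is assumed, and the helicities $H(B_j)$ need not converge to $H(B)$.

\section{Transition between fields and knots}\label{sec:transition}

The following variant of Arnold's construction approximates a field by a single knot. Its crossing number is estimated, as in \cite{FH}, in the most favorable position of the field.

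\begin{lem}\label{lem:sample}
Let $B$ be a field and $\phi$ a diffeomorphism. There are normalized knots $K_j/N_j$ which converge to $(B,|B|)$ and satisfy
\[
\limsup_j\sqrt{\cro(K_j)}/N_j\leq C\|\phi_*B\|_{L^{3/2}} .
\]
\end{lem}

\begin{proof}
Put $B'=\phi_*B$. It suffices to find polygonal knots $P_j$ in a fixed bounded set which satisfy the bound on crossing numbers and
\begin{equation}\label{eq:varifold}
\frac1{N_j}\int_{P_j}f(x,T)\,ds\longrightarrow\int f(x,B'(x))\,dx
\end{equation}
for every continuous $f(x,v)$ that is positively homogeneous of degree one in $v$. Indeed, a change of variables then gives \eqref{eq:varifold} for $K_j=\phi^{-1}(P_j)$ and $B$, and this implies the required convergence.

Let $\varphi_t$ be the flow of $B'$, and let $X$ be a round ball containing its support. Fix $h>0$ and integers $q,n$. Choose $x_1,\dots,x_n$ independently and uniformly in $X$, and let $P$ be the closed polygon with vertices
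\[
x_1,\ \varphi_h(x_1),\dots,\varphi_{qh}(x_1),\ x_2,\ \varphi_h(x_2),\ \dots,\ \varphi_{qh}(x_n),
\]
each displaced independently by a vector chosen uniformly from the ball of radius $h^2$. Almost surely $P$ is embedded. Put $N=nqh/\operatorname{vol}(X)$. The polygon consists of $n$ identically distributed pieces, each made of $q$ short edges followed by one long edge. Pieces which are not consecutive are independent.

The flow preserves volume. So, apart from the displacements, each short edge is distributed like the segment from $y$ to $\varphi_h(y)$, with $y$ uniform in $X$. For $0\le u\le1$ the maps $y\mapsto(1-u)y+u\varphi_h(y)$ tend to the identity in $C^1$ as $h\to0$. A long edge has independent endpoints with bounded densities, so its expected arclength measure has a density bounded in terms of $X$ alone. Hence, as $h\to0$ and $qh\to\infty$, the expected value of the left side of \eqref{eq:varifold} tends to the right side, and the density $\sigma$ of the expected value of $|P|/N$ tends uniformly to $|B'|$. Neither expected value depends on $n$.

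The mean number of crossings between two arcs, over all directions of projection, is at most $\frac1{2\pi}\iint|x-y|^{-2}ds\,ds'$. A piece crosses itself and its two neighbors at most $3(q+1)^2$ times. By independence and the Hardy--Littlewood--Sobolev inequality, the expected value of $\cro(P)$ is at most
\[
\frac{N^2}{4\pi}\iint\frac{\sigma(x)\sigma(y)}{|x-y|^2}\,dx\,dy+3n(q+1)^2\leq CN^2\|\sigma\|_{L^{3/2}}^2+3n(q+1)^2 .
\]
With probability at least $1/2$, $\cro(P)$ is at most twice this bound. Let $n\to\infty$. The last term is $o(N^2)$, and by the law of large numbers the left side of \eqref{eq:varifold} converges in probability to its expected value for each $f$. A diagonal argument over $h$, $q$ and a countable dense set of functions $f$ finishes the proof.
\end{proof}

Given fields $B_j$ converging to $(B,\rho)$, choose $\phi_j$ which realizes $\E(B_j)$ to within $1/j$, and then a knot far out in the sequence provided by Lemma~\ref{lem:sample}. The resulting normalized knots converge to $(B,\rho)$ and have complexity at most $C\liminf\E(B_j)$. \emph{It is therefore enough to prove the Main Theorem for knots.}

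\section{Relevant knot invariants}\label{sec:invariants}

\subsection{The torsion order}
The knot Floer homology $\mathit{HFK}^-(K)$ is a finitely generated module of rank one over $\F_2[v]$. The \emph{torsion order} $\Ord(K)$ is the least $k\geq 0$ such that $v^k$ kills its torsion submodule. We use three facts from Juh\'asz, Miller and Zemke \cite[\S1]{JMZ}.
\begin{itemize}
\item[(O1)] If $K$ and $K'$ are related by $b$ saddle moves, then $|\Ord(K)-\Ord(K')|\leq b$.
\item[(O2)] $\Ord(K\#K')=\max\{\Ord(K),\Ord(K')\}$.
\item[(O3)] $\Ord(K)\leq\br(K)-1$.
\end{itemize}
A link with $n$ components can be made into a knot by $n-1$ saddle moves. We call any such knot a \emph{fusion} of the link.

\begin{lem}\label{lem:cut}
Let $D$ be a disk whose boundary meets a diagram of a link $L$ transversally in $2n>0$ points. Then $n$ saddle moves, creating no crossings, turn $L$ into a split union $L^D\sqcup L'$, where $L^D$ is the tangle in $D$ closed up by arcs without crossings. If $L$ is a knot, and $K^D$ and $K'$ are any fusions of $L^D$ and $L'$, then
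\[
\bigl|\Ord(L)-\max\{\Ord(K^D),\Ord(K')\}\bigr|\leq2n .
\]
\end{lem}

\begin{proof}
As many strands enter $D$ as leave it, so some entering strand is next to a leaving one. A saddle move along the arc of $\partial D$ between them removes two intersection points, and we repeat. If $L$ is a knot, the result has at most $n+1$ components, so at most $n$ further moves give $K^D\#K'$. Now apply (O1) and (O2).
\end{proof}

We refer to this operation as \emph{cutting out} $D$.

\begin{lem}\label{lem:beta}
$\Ord(K)\leq C\beta(K)$.
\end{lem}

\begin{proof}
By (O1) and (O3), only the bound by $\sqrt{\cro(K)}$ needs proof. Let $f(c)$ be the largest torsion order of a knot with at most $c$ crossings. It is finite, and $f(0)=0$.

By Miller's separator theorem \cite{Miller}, a plane triangulation with $n$ weighted vertices has a simple cycle with $O(\sqrt n)$ vertices which leaves at most $2/3$ of the weight strictly on either side. Given a diagram with $c$ crossings, subdivide its edges, extend it to a triangulation with $O(c)$ vertices, and give the crossings weight one and the other vertices weight zero. Push the cycle slightly to one side. The resulting curve meets the diagram in $O(\sqrt c)$ points, and for large $c$ it has at most $3c/4$ crossings on either side.

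A link diagram has a fusion with no more crossings than itself: smooth crossings between distinct components as long as there are any, and then form a connected sum. So Lemma~\ref{lem:cut} gives $f(c)\leq f(\lfloor3c/4\rfloor)+C\sqrt c$ for large $c$, and hence $f(c)\leq C\sqrt c$.
\end{proof}

\subsection{An additive invariant}
We use the following facts about the invariants $\tau(K)$ and $\Upsilon_K(t)$ of Ozsv\'ath, Stipsicz and Szab\'o \cite{OS}, \cite[\S1 and Proposition 6.3]{OSS}.
\begin{itemize}
\item[(U1)] Both are additive under connected sum and change sign under taking mirror images. For $0<t\leq1$, both $|\tau(K)|$ and $|\Upsilon_K(t)|/t$ are at most the slice genus of $K$.
\item[(U2)] $\Upsilon_K$ is piecewise linear, $\Upsilon_K(0)=0$, and its slope at $0$ is $-\tau(K)$.
\item[(U3)] For the torus knot $T_{a,a+1}$ and $2i/a\leq t\leq(2i+2)/a$, where $0\le i<a$,
\[
\Upsilon(t)=-i(i+1)-\tfrac12a(a-1-2i)t .
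\]
\end{itemize}
For $0<t\leq1$ define
\[
\psi_t(K)=\tau(K)+\Upsilon_K(t)/t .
\]
By (U1), $\psi_t$ is additive, changes sign under taking mirror images, and differs by at most $b$ on knots related by $b$ saddle moves. For a link $L$, choose a fusion and let $\psi_t(L)$ be its value. The same three properties then hold for links, with split union in place of connected sum, up to errors bounded by a constant times the number of components.

The next lemma is known with the braid index in place of the torsion order \cite{FK}; see \cite{AL} for another relation between $\Ord$ and $\Upsilon$.

\begin{lem}\label{lem:vanish}
If $0<t\leq1/(\Ord(K)+1)$, then $\psi_t(K)=0$.
\end{lem}

\begin{proof}
Take a doubly pointed Heegaard diagram for $K$, with basepoints $w,z$ and gradings $M,A$. The complex computing $\mathit{HFK}^-(K)$ counts disks with $n_w=0$, weighted by $v^{n_z}$. It has a basis $x,y_i,z_i$, homogeneous for both gradings, in which the only nonzero differentials are $y_i\mapsto v^{k_i}z_i$, with $0\leq k_i\leq\Ord(K)$.

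For rational $t$, the $t$-modified complex of \cite{OSS} has the same generators over a polynomial ring in a root of a variable $q$. It counts all disks, with weight $q^{(2-t)n_w+tn_z}$, and is graded by $M-tA$. By definition, $\Upsilon_K(t)$ is the largest degree of a homogeneous non-torsion homology class. Substituting $v=q^t$ gives a homogeneous basis of this complex, in which the differential is $\partial=\partial_0+q^{2-t}E$. Here $\partial_0$ is the previous differential and $E$ is a module map.

By hypothesis $\epsilon_i=2-t-tk_i$ is positive. Thus $\partial y_i=q^{tk_i}z_i'$, where $z_i'=z_i+q^{\epsilon_i}Ey_i$ is a homogeneous cycle. The elements $x,y_i,z_i'$ again form a basis, since the change of basis is homogeneous and reduces to the identity at $q=0$. Write
\[
\partial x=q^{2-t}\Bigl(ax+\sum b_iy_i+\sum c_iz_i'\Bigr).
\]
The equation $\partial^2x=0$ gives $a=0$ and then $b_i=0$. Hence $x'=x+\sum c_iq^{\epsilon_i}y_i$ is a homogeneous cycle, and the homology is the direct sum of a torsion module and the free module on $x'$. So $\Upsilon_K(t)=M(x)-tA(x)$. This is linear on the whole interval in question, so by (U2) it equals $-\tau(K)t$.
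\end{proof}

\subsection{Grids}
A \emph{grid of size $n$} is a tangle diagram in a rectangle with $n$ strands in all, some horizontal and the rest vertical, in which one family passes entirely over the other. The orientations of the strands are arbitrary.

\begin{lem}\label{lem:grid}
Let $X$ be a link obtained by closing up a grid of size $n$ by arcs without crossings, and let $w$ be the sum of the signs of its crossings. Then $|\psi_t(X)-tw/4|\leq Cn$ for $0<t\leq1$.
\end{lem}

\begin{proof}
Write $\approx$ for equality up to $Cn$, and let $\psi_t$ of a braid mean $\psi_t$ of its closure. All braids below have at most $n$ strands. Cutting out one factor of a product shows that $\psi_t(\alpha\alpha')\approx\psi_t(\alpha)+\psi_t(\alpha')$.

Put $s=at/2$ and let $\vartheta$ be its fractional part. By (U2) and (U3),
\[
t\,\psi_t(T_{a,a+1})=s^2-s+\vartheta(1-\vartheta),
\]
which lies between $s^2-s$ and $s^2$. The closure of the full twist $\Delta_a^2$ is $a-1$ saddle moves from $T_{a,a+1}$. Hence $\psi_t(\Delta_a^2)\approx ta^2/4$.

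Let $\sigma_{a,b}$ be the positive braid in which $a$ parallel strands cross $b$ parallel strands. The full twist $\Delta_{a+b}^2$ is the product of $\sigma_{a,b}\sigma_{b,a}$ and the braid formed by $\Delta_a^2$ and $\Delta_b^2$ side by side. The braids $\sigma_{a,b}$ and $\sigma_{b,a}$ are conjugate by the half twist. Therefore
\[
\psi_t(\sigma_{a,b})\approx\frac t8\bigl((a+b)^2-a^2-b^2\bigr)=\frac{t\,ab}4 .
\]

Now consider $X$. If two adjacent strands of one family have opposite orientations, join them by a saddle move and retract the two resulting fingers out of the rectangle. This gives a smaller grid with the same value of $w$, still closed up without crossings. A split circle which may appear is absorbed by another saddle move. After at most $2n$ moves we reach either an unlink with $w=0$, or a grid of two coherently oriented families, of $a$ and $b$ strands, with $w=\pm ab$. The only way to close the latter without crossings is the braid closure, which is that of $\sigma_{a,b}$ or its mirror image.
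\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We begin with a single knot.

\begin{prop}\label{prop:knot}
If a knot $K$ of length $\ell$ lies in a ball of radius $R\geq2\delta$, then
\[
|H(K*\eta_\delta)|\leq C\,\frac\ell\delta\,\bigl(\Ord(K)+m_\delta(|K|)\bigr)\log\frac R\delta .
\]
\end{prop}

\begin{proof}
Both sides are unchanged by rescaling, so let $\delta=1$ and $m=m_1(|K|)$.

\smallskip
\noindent\emph{Step 1: cells.} Tile $\R^3$ by the unit cubes $Q_v$ centered at the points $v\in\Z^3$. Each edge $e$ of the lattice graph on $\Z^3$ is dual to a face $F_e$. By Lemma~\ref{lem:cells} in the appendix, there is a piecewise linear homeomorphism $\Phi$, isotopic to the identity and moving points by less than $1/10$, such that $K$ misses the edges of the \emph{cells} $\Phi(Q_v)$ and meets each face $\Phi(F_e)$ transversally in $k_e$ points, where
\begin{equation}\label{eq:counts}
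k:=\max_v\sum_{e\ni v}k_e\leq Cm,\qquad \Sigma:=\sum_ek_e\leq C\ell .
\end{equation}
Orient the lattice edges, let $a_e$ be the algebraic intersection number of $K$ with $\Phi(F_e)$, and put $\Gamma=\sum a_ee$. This is a $1$-cycle, and $|a_e|\leq k_e$.

\smallskip
\noindent\emph{Step 2: a diagram.} After a translation, every cell met by $K$ has $v=(i,j,l)$ with $0\leq l<2^r$, where $1\le r\leq C\log R$. We call $l$ the level of $v$. Isotope $K$ into a thin neighborhood of the lattice graph on these levels: apply $\Phi^{-1}$, push away from the edges of the cubes, and stretch a collar of each face along the dual edge. Now $K$ consists of a tangle near each vertex and $k_e$ parallel strands along each edge $e$. Project by
\[
(x,y,z)\longmapsto(x+\theta z,\ y+\theta z),\qquad\theta=2^{-r-1}.
\]
By moving any braiding into the tangles, we arrange that the strands along each edge project to a flat ribbon. The tangles project into small disjoint \emph{vertex disks}.

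The vertices with given $i$ and $j$ project to a short diagonal row of points. These are joined by the images of the $z$-edges, which cross nothing. The $x$-edges and $y$-edges project into the horizontal and vertical lines through these points. So ribbons cross only at the points $(i+\theta l',\,j+\theta l)$ with $l\neq l'$. There the horizontal line of level $l$ meets the vertical line of level $l'$, and the higher level passes over.

Fix $i$, $j$ and a dyadic interval in $\{0,\dots,2^r-1\}$, with halves $I^-$ and $I^+$. The crossings with $(l,l')\in I^+\times I^-$ fill a rectangle in which the diagram is a grid, and so do those with $(l,l')\in I^-\times I^+$. These rectangles are disjoint from one another and from the vertex disks, and they contain all crossings outside the vertex disks. A ribbon passes through at most $r$ rectangles near each of its ends. Hence the sizes of all the grids add up to at most $2r\Sigma$.

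Let $w$ be the sum of the signs of the crossings in the grids. Equivalently, $w$ is the signed count of the crossings of $\Gamma$, a crossing of $e$ and $e'$ having weight $a_ea_{e'}$.

\smallskip
\noindent\emph{Step 3: a bound for $w$.} If $k=0$ then $w=0$, so assume that $k\geq1$, and put
\[
t=1/(\Ord(K)+k+1).
\]
Cut out all the nonempty vertex disks and rectangles. This takes at most $Cr\Sigma$ saddle moves. The result is a split union of links $L_v$ from the vertex disks, links $X_\alpha$ from the rectangles, and an unlink, with at most $Cr\Sigma$ components in all. By Lemma~\ref{lem:grid},
\[
\psi_t(K)=\sum_v\psi_t(L_v)+\sum_\alpha\psi_t(X_\alpha)+O(r\Sigma)=\sum_v\psi_t(L_v)+\frac{tw}4+O(r\Sigma).
\]
Each $L_v$ can also be obtained by cutting out its disk alone, and that disk has at most $k$ endpoints. By Lemma~\ref{lem:cut}, every fusion of $L_v$ has torsion order at most $\Ord(K)+k$. Lemma~\ref{lem:vanish} now shows that $\psi_t(K)$ and all the $\psi_t(L_v)$ vanish. Therefore
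\begin{equation}\label{eq:w}
|w|\leq Cr\Sigma/t\leq C\ell\,\bigl(\Ord(K)+m\bigr)\log R .
\end{equation}

\smallskip
\noindent\emph{Step 4: from $w$ to the helicity.} Let $u$ be a very small generic vector. Each crossing of $\Gamma$ gives two crossings of $\Gamma$ with $\Gamma+u$, of the same sign and weight. All other crossings of $\Gamma$ with $\Gamma+u$ are between edges with a common vertex. Since $\sum a_e^2\leq k\Sigma$, we get
\[
|\lk(\Gamma,\Gamma+u)-w|\leq Ck\Sigma .
\]
This estimate persists for almost every $u$ with $|u|\leq2$. Indeed, as $u$ moves along a generic segment, an edge $e$ meets a translate $e'+u$ at most once, and only if $e$ and $e'$ are within distance $2$. Each such event changes the linking number by $\pm a_ea_{e'}$. By Gauss's formula,
\[
H(\Gamma*\eta)=\iint\lk(\Gamma+u,\Gamma+u')\,\eta(u)\eta(u')\,du\,du' ,
\]
and so
\begin{equation}\label{eq:Gamma}
|H(\Gamma*\eta)-w|\leq Ck\Sigma\leq Cm\ell .
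\end{equation}

It remains to compare $\Gamma$ with $K$. Form a $2$-chain $S$ from the cones on $K\cap\Phi(Q_v)$ with apex $v$, together with one triangle $(v,p,v')$ for each point $p$ at which $K$ passes from the cell of $v$ to that of $v'$. With suitable orientations, $\partial S=K-\Gamma$. By \eqref{eq:counts}, $S$ has area at most $Cm$ in each unit ball. Regard $S$ as a vector measure, the unit normal times area. Then $\curl(S*\eta)=K*\eta-\Gamma*\eta$ and $|S*\eta|\leq Cm$. The bilinear form associated with \eqref{eq:gauss} is symmetric, so
\[
|H(K*\eta)-H(\Gamma*\eta)|=\Bigl|\int(S*\eta)\cdot(K*\eta+\Gamma*\eta)\,dx\Bigr|\leq Cm(\ell+\Sigma)\leq Cm\ell .
\]
Together with \eqref{eq:w} and \eqref{eq:Gamma}, this proves the proposition.
\end{proof}

Now let $K_j/N_j$ converge to $(B,\rho)$, with $\rho$ supported in the ball of radius $R$ about the origin. By Lemma~\ref{lem:beta}, it is enough to prove the Main Theorem with
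\[
\omega'=\liminf_j\Ord(K_j)/N_j
\]
in place of $\omega$.

Apply a $1$-Lipschitz diffeomorphism of $\R^3$ onto the open ball of radius $3R$ which is the identity on the ball of radius $2R$. This changes neither the knot types nor the limit, so we may assume that all $K_j$ lie in the ball of radius $3R$. The fields $(K_j/N_j)*\eta_\delta$ converge uniformly to $B*\eta_\delta$. The normalized lengths converge to $\|\rho\|$, and $\limsup m_\delta(|K_j|)/N_j\leq m_\delta(\rho)$ by compactness. Dividing the inequality of Proposition~\ref{prop:knot} by $N_j^2$ and passing to the limit gives \eqref{eq:main}.

Next let $V$ be a ball whose boundary misses the support of $\rho$. We construct knots $K_j^V$ such that $K_j^V/N_j$ converges to $(B|_V,\rho|_V)$ and
\begin{equation}\label{eq:local}
\Ord(K_j^V)\leq\Ord(K_j)+o(N_j).
\end{equation}
The case already proved then applies to them. We work in coordinates in which $V$ is round; near $V$ this changes lengths by a bounded factor.

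The length of $K_j$ in a thin shell around $\partial V$ is $o(N_j)$. So some concentric sphere in the shell meets $K_j$ transversally in $2n_j=o(N_j)$ points. If $n_j=0$, let $K_j^V$ be $K_j$ or a very short unknot, according as $K_j$ is inside or outside the sphere. Otherwise, perturb $K_j$ so that no three of the points lie on a great circle and no two are antipodal. Join the entering points to the leaving points in pairs by geodesics of least total length. These arcs are disjoint, since two intersecting arcs could be exchanged for shorter ones. Saddle moves along them split $K_j$ into an inner and an outer link. Let $K_j^V$ be a fusion of the inner link by thin bands along generic segments inside the sphere.

The added arcs have total length $O(n_j)$, so the limit is as claimed. As in Lemma~\ref{lem:cut}, $K_j$ is at most $2n_j$ saddle moves from a connected sum of $K_j^V$ with another knot. This gives \eqref{eq:local}.

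Finally, if $\rho\in L^p$, then $m_\delta(\rho)\leq C\delta^{2-3/p}\|\rho\|_{L^p}$ by H\"older's inequality. For $\omega=0$ and $p>3$, the right side of \eqref{eq:main} therefore tends to zero with $\delta$. The left side tends to $|H(B)|$, because $B\in L^p$. The same argument applies to $B|_V$.\hfill$\Box$

\section{The Main Theorem as a bound on energy and writhe}\label{sec:applications}

The first two corollaries answer Question~\ref{q}.

\begin{cor}\label{cor:stable}
Let $B_0$ be a field which vanishes near the boundary of a ball $V$, and suppose that $H(B_0|_V)\neq0$. There are $\epsilon,c>0$ such that $\E(B)\geq c$ for every field $B$ with $\|B-B_0\|_{L^1}<\epsilon$.
\end{cor}

\begin{proof}
Otherwise there are fields $B_j\to B_0$ in $L^1$ with $\E(B_j)\to0$. They converge to $(B_0,|B_0|)$ with complexity zero, which contradicts the Main Theorem.
\end{proof}

Here $B$ may have zero helicity, it need not have any invariant tube, and its field lines may run freely in and out of $V$.

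Fix a nonempty bounded open set $\Omega$, and let $\mathcal V_h$ be the set of fields of helicity $h$ with compact support in $\Omega$.

\begin{cor}\label{cor:orbits}
Let $h\in\R$.
\begin{itemize}
\item[$(i)$] The fields with $\E>0$ contain a subset of $\mathcal V_h$ which is open in the $L^1$ topology and dense in the $C^\infty$ topology.
\item[$(ii)$] No orbit of the volume-preserving diffeomorphisms is dense in $\mathcal V_h$ in the $L^1$ topology. The same then holds in every $L^p$ topology, including that of the energy norm.
\end{itemize}
\end{cor}

\begin{proof}
Given $B\in\mathcal V_h$, choose two disjoint balls in $\Omega$ away from its support, and fields $B_\pm$ in them with helicities $\pm1$. Put $B_1=B_++B_-$. For every $\lambda\neq0$ the field $B+\lambda B_1$ lies in $\mathcal V_h$, and Corollary~\ref{cor:stable} applies to it. This proves $(i)$.

For $(ii)$, let $\epsilon$ and $c$ be the constants of Corollary~\ref{cor:stable} for $B_1$. Since $\E$ is homogeneous of degree one, $\E\geq\lambda c$ within distance $\lambda\epsilon$ of $\lambda B_1$, for all $\lambda>0$. For large $\lambda$ this region contains a neighborhood of $B+\lambda B_1\in\mathcal V_h$, and $\lambda c>\E(B)$. As $\E$ is constant on the orbit of $B$, the orbit misses this neighborhood.
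\end{proof}

The writhe $\Wr(K)$ of a smooth knot is the Gauss integral \eqref{eq:gauss} of $K$ with itself. For a knot of length $\ell$ and thickness one it is $O(\ell^{4/3})$ \cite{CDG}, and torus knots attain this order \cite{CKS}. For simple knots it is much smaller.

\begin{cor}\label{cor:writhe}
If $K$ has length $\ell$ and an embedded normal tube of radius one, then
\[
|\Wr(K)|\leq C\sqrt{\br(K)}\ \ell\log\ell .
\]
In particular, the writhe of a thick unknot is $O(\ell\log\ell)$.
\end{cor}

\begin{proof}
Comparing volumes shows that $K$ has length at most $Cs^3$ in a ball of radius $s\geq1$. So $m_\delta(|K|)\leq C\delta^2$ for $\delta\geq1$. By Newton's shell theorem, $H(K*\eta_\delta)$ is the Gauss integral of $K$ with its integrand multiplied by a factor in $[0,1]$, which equals $1$ when $|x-y|\geq2\delta$. For $|x-y|\leq1$ the integrand is bounded, since the curvature is at most one and such points are at bounded distance along $K$ \cite{LSDR}. Summing over dyadic shells for $1\leq|x-y|\leq2\delta$ gives
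\[
|\Wr(K)-H(K*\eta_\delta)|\leq C\ell\delta .
\]
Now apply Proposition~\ref{prop:knot} and (O3), with $\delta=\sqrt{\br(K)}$ and $R=\max\{\ell,2\delta\}$.
\end{proof}

We close with a converse. Let $\Lambda$ be a framed link, with a tubular neighborhood $\Lambda\times[-1,1]^2$ realizing the framing. Let $g$ be a smooth probability density supported in the open square. The \emph{tube field}
\[
B_\Lambda=\int(\Lambda\times\{y\})\,g(y)\,dy
\]
has unit flux along each component, and its helicity is the linking number of $\Lambda$ with its push-off.

\begin{prop}\label{prop:tubes}
There are normalized unknots converging to $(B_\Lambda,\rho)$ for some bounded, compactly supported density $\rho$ if and only if $H(B_\Lambda)=0$.
\end{prop}

\begin{proof}
Necessity is part of the Main Theorem. Conversely, choose disjoint bands whose saddle moves turn $\Lambda$ into an unknot $U$; for instance, smooth all crossings of a diagram and merge the resulting circles. Arrange that each band leaves $\Lambda$ along $\Lambda\times[0,1]\times\{0\}$ and otherwise avoids the tubes. The bands and the annuli $\Lambda\times[-1,1]\times\{0\}$ form an oriented surface $F$. Extend the tubes to a thickening $F\times[-1,1]$. The curves $U$ and $\Lambda$ are homologous in $F$, so the framing which $F$ induces on $U$ is $H(B_\Lambda)=0$.

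Choose points $y_1,\dots,y_N$ in the square which become equidistributed with respect to $g$, have strictly increasing second coordinates, and satisfy $\sum|y_{i+1}-y_i|=o(N)$. This can be done by running back and forth through about $\sqrt N$ thin horizontal rows. The curve $\Lambda\times\{y_i\}$ lies in a parallel copy of $F$. In that copy, perform the saddle moves along very thin sub-bands, whose position across each band is given by the first coordinate of $y_i$. The resulting curve $U_i$ is isotopic to $U$ within its copy of $F$. Thus the $U_i$ are zero-framed parallel copies of an unknot, and they bound disjoint parallel disks. Joining consecutive copies by thin bands along the segments $[y_i,y_{i+1}]$, in a cross-section of a tube, gives an unknot $K_N$.

The joining bands have total length $o(N)$. The two sides of each sub-band cancel in the limit, and their arclength spreads over the thickened bands with bounded density. Hence $K_N/N$ converges to $(B_\Lambda,\rho)$ with $\rho$ bounded.
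\end{proof}

\begin{rem}
By Proposition~\ref{prop:tubes}, zero-framed Borromean tubes are a weak limit of unknots. So the helicity is the only invariant of framed links which obstructs such limits, and Milnor's higher invariants do not. Applying the proposition to a Hopf link beside its mirror image shows that, in the Main Theorem, $\rho$ and not merely $B$ must vanish near $\partial V$.

Three questions remain open. We do not know whether Proposition~\ref{prop:tubes} holds for every field of zero helicity, whether the exponent $p>3$ in the Main Theorem can be lowered to $3/2$, or whether Borromean tubes have an $L^1$-neighborhood on which $\E$ is bounded below.
\end{rem}

\appendix
\section{About the cells}

Here we choose the cells used in Step 1 of the proof of Proposition~\ref{prop:knot}. The argument is a version of the deformation theorem of Federer and Fleming \cite{FF}. A translation of the tiling would not suffice, because every face must be good at once. Write $F^+$ for the set of points within distance $1$ of a face $F$.

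\begin{lem}\label{lem:cells}
For every knot $K$ there is a piecewise linear homeomorphism $\Phi$, isotopic to the identity and moving points by less than $1/10$, with the following properties. The knot misses the images of the edges of the cubes $Q_v$, and for every face $F$ it meets $\Phi(F)$ transversally in at most $C|K|(F^+)$ points.
\end{lem}

\begin{proof}
Triangulate the tiling periodically without adding vertices, so that each face consists of two triangles. Displace the vertices independently and uniformly in a ball $D$ of small fixed radius, and extend affinely over the simplices. The resulting map $\Phi$ differs from the identity by a map with Lipschitz constant less than one. It is therefore a homeomorphism isotopic to the identity. Almost surely $K$ is in general position with respect to the image of the triangulation.

Let $k_F$ be the number of points of $K\cap\Phi(F)$. Once the differences between the displacements of its three vertices are fixed, a triangle of $\Phi(F)$ ranges over translates of one triangle $T$. The area formula gives
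\[
\int_D\#\bigl(K\cap(T+u)\bigr)\,du\leq\operatorname{area}(T)\,|K|(F^+).
\]
Integrating over the differences shows that the expected value of $k_F$ is at most $C|K|(F^+)$.

Only finitely many faces come near $K$. Fix the displacements of their vertices one at a time. Each step affects the conditional expectation of $k_F$ only for the twelve faces containing the vertex. By Markov's inequality, each of these grows by a factor greater than $13$ with probability at most $1/13$. So we can choose the displacement so that none of them does, and so that general position still holds almost surely. A face has four vertices, so in the end $k_F\leq13^4\,C|K|(F^+)$ for every $F$.
\end{proof}

\end{document}
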